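# The quasi-isometry classification of homogeneous spaces of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify simply connected homogeneous Riemannian manifolds of nonpositive curvature up to quasi-isometry. Two of them are quasi-isometric if and only if their associated completely solvable Lie groups are isomorphic. In negative curvature this proves the conjecture, going back to Hamenstädt, that quasi-isometric purely real Heintze groups are isomorphic. The main tool is a linearization theorem for maps between nilpotent groups. It implies that bilipschitz equivalent purely real homogeneous groups are isomorphic, extending Pansu's theorem on Carnot groups. Combined with a recent height theorem, it also classifies the unimodular completely solvable groups of Anosov type.

## 1. Introduction

Symmetric spaces of noncompact type were classified up to quasi-isometry by Mostow [Mos] and Kleiner–Leeb [KL1]. The finitely generated groups quasi-isometric to them were determined in [KL2]. Symmetric spaces form a small part of the class of *homogeneous Hadamard manifolds*, the simply connected homogeneous Riemannian manifolds of nonpositive sectional curvature. We classify this whole class.

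### 1.1. Results

Let $A$ be a finite-dimensional real vector space. An **$A$-group** is a simply connected nilpotent Lie group $N$ with a continuous action $\alpha$ of $A$ by automorphisms, such that
$$\mathfrak n=\bigoplus_{\chi\in A^*\setminus\{0\}}\mathfrak n_\chi,\qquad e^{-\chi(a)}\alpha_a \text{ is unipotent on }\mathfrak n_\chi\text{ for all }a\in A.$$
The $\chi$ with $\mathfrak n_\chi\ne0$ are the **weights**. Thus weights are real and nonzero, and Jordan blocks are allowed. If $A=\mathbb R$, $N\neq1$ and all weights are positive, then $N\rtimes\mathbb R$ is a **purely real Heintze group**. Every negatively curved homogeneous manifold is bilipschitz to such a group, by [He] and the construction that follows.

Let $M$ be a homogeneous Hadamard manifold. By Azencott–Wilson [AW], $M$ is isometric to a group $N\rtimes_\beta A$ with a left-invariant metric, where $N$ is simply connected nilpotent, $A$ is a vector group, and $A\perp\mathfrak n$. Moreover, there is $b\in A$ such that all eigenvalues of $\beta_b$ on $\mathfrak n$ have modulus $>1$. (The Euclidean de Rham factor is included in $A$ and acts trivially.)

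The Jordan decomposition gives $\beta_a=\alpha_a\kappa_a$, where $\alpha$ and $\kappa$ are commuting actions by automorphisms, $\alpha_a$ has positive eigenvalues, and $\kappa(A)$ is relatively compact. Then $(N,\alpha)$ is an $A$-group whose weights are all positive on $b$. Put
$$S(M)=N\rtimes_\alpha A .$$
Since $\kappa$ is bounded, the identity of $N\times A$ is a bilipschitz diffeomorphism from $M$ to $S(M)$. For a symmetric space of noncompact type, $S(M)$ is the Iwasawa group.

**Theorem 1.** *Two homogeneous Hadamard manifolds $M,M'$ are quasi-isometric if and only if $S(M)\cong S(M')$. In that case they are bilipschitz diffeomorphic.*

In particular, $S(M)$ is independent of the choices. The negatively curved case is proved first. A *homogeneous distance* on an $\mathbb R$-group with positive weights is a left-invariant distance $\varrho$ that induces the manifold topology and satisfies $\varrho(\alpha_tx,\alpha_ty)=e^t\varrho(x,y)$.

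**Theorem 2.** *(a) If two $\mathbb R$-groups with homogeneous distances are bilipschitz equivalent, then they are equivariantly isomorphic.*

*(b) Quasi-isometric purely real Heintze groups are isomorphic.*

The method also applies without a curvature condition. Say that $N\rtimes A$ is of **Anosov type** if $N$ is an $A$-group whose weights span $A^*$.

**Theorem 3.** *Quasi-isometric unimodular groups of Anosov type are isomorphic.*

This classifies, for example, the fundamental groups of mapping tori of Anosov automorphisms of nilmanifolds (Corollary 4.3). Theorem 3 uses the recent preprint [O]. Theorems 1 and 2 do not.

### 1.2. Previous work

All three theorems give cases of Cornulier's conjecture that quasi-isometric completely solvable Lie groups are isomorphic [C, Conjecture 19.113]. Our method needs nonzero weights, and it says nothing about the nilpotent case of that conjecture.

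The conjecture proved in Theorem 2(b) goes back to Hamenstädt [Ha]; see [C] and [KLN, Conjecture H3]. The main known cases were:

- groups of Carnot type (Pansu [Pa], Carrasco Piaggio [CP]);
- abelian $N$ (Xie [X1]);
- Heisenberg groups $N$ (Xie [X2], Carrasco Piaggio–Sequeira [CS]);
- a class of extensions of Carnot groups by Carnot groups (Dymarz–Fisher–Xie [DFX]).

In general only partial invariants were known. These include the characteristic polynomial of the derivation up to scale [CS] and the quasi-isometry type of $N$ (Kivioja–Le Donne–Nicolussi Golo [KLN]).

In higher rank, Theorem 1 was known for symmetric spaces [KL1], for certain products, and for special families such as the five-dimensional family of Bourdon and Rémy. See Grayevsky–Pallier [GP] for these and related results. For Theorem 3, the principal earlier results concern abelian $N$ (Farb–Mosher [FM], Eskin–Fisher–Whyte [EFW], Peng [Pe]).

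### 1.3. Method

A bilipschitz map of homogeneous groups need not have a derivative anywhere, because it can contain a Weierstrass-type shear. So we change the map, making it a homomorphism one dimension at a time.

We put an invariant measure on the compact space of translates and rescalings of the map, following the viewpoint of Gromov and Shalom [Sh]. The ergodic theorem straightens a direction of least weight; this plays the role of Pansu differentiation. The Mautner phenomenon [Moo] moves the straight direction into the center. After passing to a quotient, the remaining error lies in an abelian normal subgroup, where it can be averaged away. Amenability was used to remove shears in a related way in [DFX]. Section 5 follows Mostow's scheme of flats and walls, again with an invariant measure.

### 1.4. Quoted results

Besides the structure theorem of [AW] and standard facts, we use the following.

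**(Q1)** [KLN, Proposition 1.5], which rests on work of Pansu, Carrasco Piaggio and Le Donne–Xie. *If two purely real Heintze groups $N\rtimes\mathbb R$ and $N'\rtimes\mathbb R$ are quasi-isometric, then, after the parameter of each action is rescaled by a positive constant, $N$ and $N'$ carry homogeneous distances for which they are bilipschitz equivalent.*

**(Q2)** Lang–Schroeder [LS]. *Let $M$ be a locally compact cocompact Hadamard space containing a $k$-flat but no $(k+1)$-flat, where $k\ge1$. For all $\ell,C$ there is $D$ with the following property. If $P:\mathbb R^k\to M$ is an $(\ell,C)$-quasi-isometric embedding and $E$ is a $k$-flat with $d(P(v),E)=o(|v|)$, then $P(\mathbb R^k)$ is at Hausdorff distance at most $D$ from $E$.*

**(Q3)** A special case of the uniform bounded height theorem of [O]. *Let $S=N\rtimes A$ be unimodular of Anosov type, with projection $\pi:S\to A$. For every self-quasi-isometry $F$ of $S$ there is $T\in GL(A)$ such that $\pi F-T\pi$ is bounded.*

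## 2. The linearization theorem

Fix a norm on $A$, and write $\alpha$ for the action on every $A$-group. An **eigenvector** of weight $\chi$ is a vector $X\ne0$ with $\alpha_aX=e^{\chi(a)}X$ for all $a$. Every nonzero $A$-invariant subspace contains an eigenvector. A quotient of an $A$-group by a connected normal $A$-invariant subgroup is an $A$-group. We repeatedly use:

**(B)** A finite sum $\sum p_j(t)e^{\lambda_jt}$, with polynomials $p_j$ and real $\lambda_j$, is constant if it is bounded on $\mathbb R$.

Let $N,N'$ be $A$-groups. The group $S=N\rtimes A$ has the law $(x,a)(y,a')=(x\,\alpha_ay,\,a+a')$. It acts on the right on the continuous maps $f:N\to N'$ with $f(e)=e$ by
$$\big(f\cdot(x,a)\big)(y)=\alpha_{-a}\big(f(x)^{-1}f(x\,\alpha_ay)\big).$$
In particular, $f(xy)=f(x)\,(f\cdot x)(y)$.

The **hull** $\mathcal H(f)$ is the closure of $f\cdot S$ for locally uniform convergence. Call $f$ **uniform** if $\mathcal H(f)$ is compact. Call it **bi-uniform** if it is a homeomorphism and both $f$ and $f^{-1}$ are uniform. Since $(f\cdot(x,a))^{-1}=f^{-1}\cdot(f(x),a)$, every map in the hull of a bi-uniform map is bi-uniform.

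**Theorem 4.** *If there is a bi-uniform map $N\to N'$, then there is an $A$-equivariant Lie group isomorphism $N\to N'$.*

### 2.1. Invariant measures

Let $f$ be uniform. As $S$ is solvable, $\mathcal H(f)$ carries an ergodic $S$-invariant probability measure $\mu$. We call its support $\Omega$ an **ergodic set** of $f$. It is compact and $S$-invariant. Continuous functions on $\Omega$ that agree almost everywhere agree everywhere.

**Lemma 2.1 (Mautner).** *Consider a continuous unitary representation of $S$.*

*(a) An $A$-fixed vector is $S$-fixed.*

*(b) Let $X\in\mathfrak n$ and $Z\in[X,\mathfrak n]$, with $[X,Z]=0$. A vector fixed by $\exp\mathbb RX$ is fixed by $\exp\mathbb RZ$.*

*Proof.* Suppose that $h_k$ fixes $\xi$, that $u_k\to e$, and that $h_ku_kh_k^{-1}\to u$. Then $\|u\xi-\xi\|=\lim\|u_k\xi-\xi\|=0$.

For (a), let $u\in\exp\mathfrak n_\chi$, choose $a$ with $\chi(a)>0$, and take $h_k=ka$ and $u_k=\alpha_{-ka}u$. Such elements $u$ generate $N$.

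For (b), write $Z=[X,V]$ and take $h_k=\exp kX$ and $u_k=\exp(sV/k)$. Then $h_ku_kh_k^{-1}=\exp(sV/k+sZ)\to\exp sZ$. ∎

In the next three lemmas, $\Omega$ is an ergodic set of a uniform map $N\to N'$.

**Lemma 2.2.** *Let $K\le N$ be connected and $A$-invariant, and let $p:N'\to N''$ be an equivariant homomorphism of $A$-groups. If $p\circ g|_K$ is a homomorphism for every $g\in\Omega$, then this homomorphism is $A$-equivariant and independent of $g$.*

*Proof.* Its differential $T_g:X\mapsto\log p(g(\exp X))$ is continuous in $g$, hence bounded. We have $T_{g\cdot a}=\alpha_{-a}T_g\alpha_a$, and by (B) this equals $T_g$. So $T_g$ is equivariant and $g\mapsto T_g$ is $A$-invariant. It is constant by Lemma 2.1(a) and ergodicity. ∎

### 2.2. A straight central direction

Call an eigenvector $X\in\mathfrak n$ of weight $\chi$ **straight** if $t\mapsto g(\exp tX)$ is a homomorphism for every $g\in\Omega$. By Lemma 2.2, applied to the maps $g\cdot x$, there is then $Y\in\mathfrak n'$ with $\alpha_aY=e^{\chi(a)}Y$ and
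$$g(x\exp tX)=g(x)\exp tY\qquad(g\in\Omega,\ x\in N,\ t\in\mathbb R).\tag{2.1}$$

**Lemma 2.3.** *Let $X\in\mathfrak n$ be an eigenvector of weight $\chi$. If $|\chi|\le|\nu|$ for every weight $\nu$ of $N'$, then $X$ is straight.*

*Proof.* Choose a central series $N'=N'_0\supset N'_1\supset\dots\supset1$ of connected $A$-invariant subgroups with one-dimensional quotients. We prove by induction on $j$ that $g(\exp tX)$ is a homomorphism in $t$ modulo $N'_j$, for all $g\in\Omega$.

Assume this for $j$. By Lemma 2.2 the homomorphism is $\exp t\bar Y$, where $\bar Y$ is independent of $g$ and $\alpha_a\bar Y=e^{\chi(a)}\bar Y$. Work modulo $N'_{j+1}$. Let $Y$ be a lift of $\bar Y$, and let $U$ span the central line $\mathfrak n'_j/\mathfrak n'_{j+1}$, of weight $\nu$. Then
$$g(\exp tX)=\exp\big(tY+z(g,t)U\big)$$
for a continuous real function $z$. Define $c(a)$ by $e^{\chi(a)}\alpha_{-a}Y=Y+c(a)U$. The definition of the action gives
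$$z(g,s+t)=z(g,s)+z(g\cdot\exp sX,\,t),\tag{2.2}$$
$$z(g\cdot a,t)=e^{-\nu(a)}z\big(g,e^{\chi(a)}t\big)+c(a)t.\tag{2.3}$$
By (2.2) and the mean ergodic theorem, $z(\cdot,t)/t$ converges in $L^2(\mu)$ to a function $m$ as $|t|\to\infty$. Put
$$q(t)=\|z(\cdot,2t)-2z(\cdot,t)\|_{L^2(\mu)}.$$
Then $q(t)=o(|t|)$ as $|t|\to\infty$, and $q(t)\to0$ as $t\to0$. By (2.3) and the invariance of $\mu$,
$$q\big(e^{\chi(a)}t\big)=e^{\nu(a)}q(t).$$

Suppose $q(t)\ne0$ for some $t$. Then $\nu$ vanishes on $\ker\chi$, so $\nu=\theta\chi$ for some $\theta$, and $q(\lambda t)=\lambda^\theta q(t)$ for all $\lambda>0$. The behavior of $q$ at $0$ and at infinity forces $0<\theta<1$. This contradicts $|\chi|\le|\nu|$.

Hence $q\equiv0$. For $t\neq 0$ it follows that $z(\cdot,t)/t=z(\cdot,2^nt)/(2^nt)\to m$. By continuity, $z(g,t)=t\,z(g,1)$ for all $g\in\Omega$. This completes the induction. ∎

**Lemma 2.4.** *If $\mathfrak n$ has a straight eigenvector, then it has a central straight eigenvector.*

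*Proof.* Let $X$ be straight, with $Y$ as in (2.1). If $x\in N$ commutes with $\exp\mathbb RX$, then
$$(g\cdot\exp tX)(x)=g(\exp tX)^{-1}g(x\exp tX)=\exp(-tY)\,g(x)\exp(tY).$$
The left side is bounded in $t$ and the right side is polynomial. By (B),
$$(g\cdot\exp tX)(x)=g(x),\quad\text{and}\quad g(x)\text{ commutes with }\exp\mathbb RY.\tag{2.4}$$

Suppose $X$ is not central. Then $\operatorname{ad}X$ is a nonzero nilpotent operator on $\mathfrak n$, so $\ker\operatorname{ad}X\cap[X,\mathfrak n]\ne0$. This subspace is $A$-invariant, so it contains an eigenvector $Z$.

By (2.4), the function $g\mapsto g(\exp sZ)$ is invariant under $\exp\mathbb RX$. By Lemma 2.1(b), applied to its coordinates, it is invariant under $\exp\mathbb RZ$. Therefore
$$g(\exp(t+s)Z)=g(\exp tZ)\,(g\cdot\exp tZ)(\exp sZ)=g(\exp tZ)\,g(\exp sZ).$$
So $Z$ is straight. It lies deeper than $X$ in the lower central series, so repeating this step ends at a central straight eigenvector. ∎

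**Proposition 2.5.** *Let $f:N\to N'$ be bi-uniform, with $N\ne1$. There are $g\in\mathcal H(f)$ and central eigenvectors $X\in\mathfrak n$, $Y\in\mathfrak n'$ of the same weight such that $g(x\exp tX)=g(x)\exp tY$ for all $x,t$.*

*Proof.* Maps in $\mathcal H(f)$ and $\mathcal H(f^{-1})$ are injective, so for them the vector $Y$ in (2.1) is nonzero.

Let $\chi$ have least norm among the weights of $N$ and $N'$ together. If $\chi$ is a weight of $N'$, then Lemma 2.3 applied to $f^{-1}$ shows that it is also a weight of $N$. So it is a weight of $N$ in every case.

Lemmas 2.3 and 2.4 now give a central straight eigenvector $X$ for an ergodic set $\Omega$ of $f$. Take any $g\in\Omega$. Since (2.4) holds for every $x\in N$ and $g$ is onto, $Y$ is central. ∎

### 2.3. Proof of Theorem 4

Let $f:N\to N'$ be uniform, and let $L\le N$ be connected, normal and $A$-invariant. Call $(f,L)$ **admissible** if:

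1. $\varphi=f|_L$ is an $A$-equivariant isomorphism onto a normal subgroup $L'\le N'$;
2. $f(xv)=f(x)\varphi(v)$ for all $x\in N$ and $v\in L$;
3. the induced map $\bar f:N/L\to N'/L'$ is bi-uniform.

By hypothesis there is an admissible pair with $L=1$. An admissible pair with $L=N$ proves the theorem. So let $(f,L)$ be admissible with $L\ne N$. We construct an admissible pair whose subgroup has dimension $\dim L+1$.

**Step 1: a new direction.** For every $g\in\mathcal H(f)$ the pair $(g,L)$ is admissible, with the same $\varphi$. By compactness, $g\mapsto\bar g$ maps $\mathcal H(f)$ onto $\mathcal H(\bar f)$. By Proposition 2.5 we may therefore replace $f$ by a map in its hull and assume that
$$\bar f(\bar x\exp tX)=\bar f(\bar x)\exp tY,\tag{2.5}$$
where $X\in\mathfrak n/\mathfrak l$ and $Y\in\mathfrak n'/\mathfrak l'$ are central eigenvectors of the same weight. Identity (2.5) then holds throughout $\mathcal H(\bar f)$.

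Let $K\le N$ and $K'\le N'$ be the preimages of $\exp\mathbb RX$ and $\exp\mathbb RY$. Let $W$ be the center of $L'$. These three subgroups are connected, normal and $A$-invariant, and $W$ is a vector group.

**Step 2: $f\cdot k\equiv f\pmod W$ for all $k\in K$.** Fix $x\in N$. For $v\in L$ we have
$$(f\cdot v)(x)=\varphi(v)^{-1}f(x)\,\varphi(x^{-1}vx).$$
This is bounded in $v$ and polynomial in $\log v$, so it equals $f(x)$. Thus conjugation by $f(x)$ on $L'$ corresponds under $\varphi$ to conjugation by $x$ on $L$. Consequently $f$ is a homomorphism modulo the centralizer $C_{N'}(L')$, and $f\cdot k\equiv f$ modulo this centralizer.

Since $X$ and $Y$ are central, (2.5) also gives $f\cdot k\equiv f\pmod{L'}$. The claim follows because $C_{N'}(L')\cap L'=W$.

**Step 3: averaging.** A bounded random variable $P$ with values in a single coset $pW$ has a barycenter
$$\operatorname{bar}P=p\exp\mathbb E\big[\log(p^{-1}P)\big].$$
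As $W$ is abelian, this does not depend on the representative $p$. Conjugation and $\alpha_a$ act linearly on $W$, and $(pw)(p'w')=pp'\,(p'^{-1}wp')\,w'$. Hence, for any two such random variables,
$$\operatorname{bar}(PQ)=\operatorname{bar}P\,\operatorname{bar}Q,\qquad \operatorname{bar}(P^{-1})=(\operatorname{bar}P)^{-1},\qquad \operatorname{bar}(\alpha_aP)=\alpha_a\operatorname{bar}P.\tag{2.6}$$

By Step 2, the nonempty compact set $\{g\in\mathcal H(f):g\equiv f \bmod W\}$ is $K$-invariant. Since $K$ is amenable, this set carries a $K$-invariant probability measure $\rho$. Define
$$f_1(x)=\operatorname{bar}_{g\sim\rho}\,g(x).$$
By (2.6), for all $s\in S$,
$$(f_1\cdot s)(x)=\operatorname{bar}_{g\sim\rho}(g\cdot s)(x)=(f\cdot s)(x)\,\exp\int\log\big((f\cdot s)(x)^{-1}(g\cdot s)(x)\big)\,d\rho(g).$$
All the maps $f\cdot s$ and $g\cdot s$ lie in the compact set $\mathcal H(f)$. So the maps $f_1\cdot s$ are equicontinuous and locally uniformly bounded, and $f_1$ is uniform.

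The same formula and the invariance of $\rho$ give $f_1\cdot k=f_1$ for $k\in K$. By (2.6) we have $f_1(xv)=f_1(x)\varphi(v)$ for $v\in L$. Also $\bar f_1=\bar f$, because $W\le L'$. Thus $(f_1,L)$ is admissible.

**Step 4: conclusion.** As $K$ is normal in $S$, it fixes every $g\in\mathcal H(f_1)$. This means that $g(kx)=g(k)g(x)$ for $k\in K$ and $x\in N$. In particular $g|_K$ is a homomorphism.

Let $\Omega$ be an ergodic set of $f_1$. By Lemma 2.2, all $g\in\Omega$ restrict to the same $A$-equivariant homomorphism $\psi$ on $K$. Applying this to $g\cdot x$ gives
$$g(xk)=g(x)\psi(k)\qquad(x\in N,\ k\in K).$$
The map $\psi$ extends $\varphi$, and by (2.5) it induces an isomorphism $K/L\to K'/L'$. So $\psi:K\to K'$ is an isomorphism. Finally, $\bar g$ is bi-uniform and maps cosets of $K/L$ onto cosets of $K'/L'$. It therefore induces a bi-uniform map $N/K\to N'/K'$. Hence $(g,K)$ is admissible. ∎

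## 3. Negative curvature

*Proof of Theorem 2.* Let $f:N\to N'$ be $\ell$-bilipschitz for homogeneous distances, normalized by $f(e)=e$. Every $f\cdot s$ is $\ell$-bilipschitz and fixes $e$. Homogeneous distances are proper, so $f$ is uniform by Arzelà–Ascoli. The same holds for $f^{-1}$. Theorem 4 gives (a), and (b) follows from (a) and (Q1). ∎

Cornulier [C] reduced the classification of all focal (that is, amenable and non-elementary) hyperbolic locally compact groups to Theorem 2(b), using work of Dymarz for groups of mixed type. His reduction now gives:

**Corollary 3.1.** *Two focal hyperbolic locally compact groups are quasi-isometric if and only if they are commable, that is, joined by a finite zigzag of continuous proper homomorphisms with cocompact image.*

## 4. Height-respecting quasi-isometries

Give $S=N\rtimes A$ a left-invariant Riemannian metric $d$ with $A\perp\mathfrak n$. The **height** $\pi:S\to A$ is $1$-Lipschitz, and it is isometric on each coset $xA=\{x\}\times A$. Moreover
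$$d\big((x,a),(y,a)\big)=d\big(e,\alpha_{-a}(x^{-1}y)\big)\le\big|\alpha_{-a}\log(x^{-1}y)\big|.\tag{4.1}$$
The only element of $N$ with bounded $A$-orbit is $e$. Hence distinct cosets $xA$ are at infinite Hausdorff distance. By compactness we also obtain:

**(E)** For every $R$ and every neighborhood $V$ of $e$ in $N$, there is $T$ such that $x^{-1}y\in V$ whenever $d((x,a),(y,a))\le R$ for all $|a|\le T$.

We need the standard shadowing lemma.

**Lemma 4.1.** *Let $\sigma=\alpha_{-b}$, where no weight of $N$ vanishes on $b$. Let $(m_k)_{k\in\mathbb Z}$ be a sequence in $N$ such that all $\sigma(m_k)^{-1}m_{k+1}$ lie in a compact set $Q$. Then there is a unique $y\in N$ such that $\sigma^k(y)^{-1}m_k$ is bounded. The bound depends only on $Q$ and $\sigma$.*

*Proof.* Uniqueness holds because only $e$ has a bounded $\sigma$-orbit.

For existence, use induction on $\dim N$. Let $U$ be a central eigenvector, with $\sigma U=\lambda U$ and $0<\lambda\ne1$. Applying the lemma modulo $\exp\mathbb RU$ gives $y_0$ with $\sigma^k(y_0)^{-1}m_k=p_k\exp(z_kU)$, where $p_k$ is uniformly bounded. The hypothesis then bounds $z_{k+1}-\lambda z_k$ uniformly. Summing a geometric series gives $z_k=c\lambda^k+O(1)$ for some $c$, with a uniform error. Take $y=y_0\exp(cU)$. ∎

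**Proposition 4.2.** *Let $N,N'$ be $A$-groups. If there is a quasi-isometry $F:N\rtimes A\to N'\rtimes A$ with $\pi'F-\pi$ bounded, then $N$ and $N'$ are equivariantly isomorphic.*

*Proof.* After a bounded change, $F(x,a)=(n_x(a),a)$. Choose $b$ on which no weight of $N'$ vanishes. Apply Lemma 4.1 to $m_k=\alpha_{-a-kb}\,n_x(a+kb)$. This gives $y(x,a)\in N'$ such that
$$d\big(F(x,a+kb),\,(y(x,a),a+kb)\big)\le D\qquad(k\in\mathbb Z),$$
with $D$ independent of $x$ and $a$. For fixed $x$ and two values of $a$, the sequences $F(x,a+kb)$ stay a bounded distance apart. By (4.1), $y(x,a)=f(x)$ is therefore independent of $a$. So $F$ is within $D$ of the map $(x,a)\mapsto(f(x),a)$. After a left translation, $f(e)=e$.

For $g\in f\cdot S$, the map $(x,a)\mapsto(g(x),a)$ is obtained from this one by composing with left translations on both sides. So all these maps are quasi-isometries with common constants, and the maps $g$ are locally uniformly bounded.

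Given $T$, if $x^{-1}y$ is close enough to $e$, then $d((x,a),(y,a))\le1$ for $|a|\le T$. Hence $d((g(x),a),(g(y),a))\le R$ for $|a|\le T$, with $R$ independent of $g$ and $T$. By (E), the family $f\cdot S$ is equicontinuous. Thus $f$ is uniform.

A coarse inverse of $F$ yields in the same way a map $f^-$. It is inverse to $f$, because distinct cosets of $A$ are at infinite Hausdorff distance, and it is uniform by the same argument. Now apply Theorem 4. ∎

*Proof of Theorem 3.* Let $F:S\to S'$ be a quasi-isometry with coarse inverse $F^-$. The product $S\times S'$ is unimodular of Anosov type. Apply (Q3) to its self-quasi-isometry $(s,s')\mapsto(F^-(s'),F(s))$, and restrict to each factor. We obtain linear maps $\Theta:A\to A'$ and $\Theta':A'\to A$ such that $\pi'F-\Theta\pi$ and $\pi F^--\Theta'\pi'$ are bounded. They are mutually inverse, since $F$ and $F^-$ are coarse inverses. Identify $A'$ with $A$ by $\Theta$ and apply Proposition 4.2. ∎

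Let $\Lambda$ be a lattice in a simply connected nilpotent group $N\ne1$. Let $\phi\in\operatorname{Aut}\Lambda$ be Anosov, meaning that it has no eigenvalue of modulus one on $\mathfrak n$. Write $\phi=e^{D_\phi}\kappa$ with commuting factors, where $D_\phi$ is a derivation with real eigenvalues and $\kappa$ generates a relatively compact group.

**Corollary 4.3.** *Two such groups $\Lambda\rtimes_\phi\mathbb Z$ and $\Lambda'\rtimes_{\phi'}\mathbb Z$ are quasi-isometric if and only if some Lie algebra isomorphism $\mathfrak n\to\mathfrak n'$ carries $D_\phi$ to a nonzero multiple of $D_{\phi'}$.*

*Proof.* Both $\Lambda\rtimes_\phi\mathbb Z$ and $N\rtimes_{D_\phi}\mathbb R$ are closed cocompact subgroups of $N\rtimes(\mathbb R\times\overline{\langle\kappa\rangle})$, so they are quasi-isometric. The second is of Anosov type, and it is unimodular because $\det\phi=\pm1$. The proof of Theorem 3 produces the required isomorphism. The converse is immediate. ∎

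## 5. Nonpositive curvature

Let $S=S(M)=N\rtimes A$ and $S'=S(M')=N'\rtimes A'$. We use the left-invariant metrics $d$ of Section 4. They are bilipschitz to the Hadamard metrics, in which the cosets $xA$ and $x'A'$ are flats, isometrically parametrized by height.

If all weights are positive on $b$, there are constants $c,C>0$ with
$$\|\alpha_{-tb+a}\|\le Ce^{-ct+C|a|}\qquad(t\ge0).\tag{5.1}$$

### 5.1. Rays and factors

A **ray** of $S$ is a half-line $r=\mathbb R_{>0}\chi\subset A^*$ through a weight $\chi$. Write $\ker r=\ker\chi$, and let $N_r$ be the connected subgroup with Lie algebra $\bigoplus_{\nu\in r}\mathfrak n_\nu$. No two rays are opposite, since all are positive on $b$.

**Lemma 5.1.** *The subgroup $\ker r$ acts trivially on $N_r$.*

*Proof.* For $u\in N$ and $t\geq 0$, (4.1) gives $d(e,u)\le2t|b|+|\alpha_{-tb}\log u|$. By (5.1), $d(e,u)\le C\log(2+|\log u|)$.

Let $u\in N_r$ and $a\in\ker r$. Then $\alpha_{-ta}\log u$ is polynomial in $t$. So the geodesics $(e,ta)$ and $(u,ta)$ of $M$ diverge at most logarithmically as $t\to\pm\infty$. Their distance in $M$ is convex in $t$, hence constant. Thus $\alpha_{-ta}u$ is bounded, and it is constant by (B). ∎

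Call a ray **isolated** if it is not in the linear span of the other rays. Let $U_1,\dots,U_m\subset A^*$ be the lines spanned by the isolated rays, and let $U_0$ be the span of the remaining rays. Their sum is direct. Choose a complement $U_E$ to it in $A^*$, and let
$$A=A_E\oplus A_0\oplus\dots\oplus A_m$$
be the dual decomposition. Let $N_i$ be the connected subgroup whose Lie algebra is the sum of the weight spaces with weights in $U_i$.

A sum of two weights from different $U_i$ is not a weight, so the groups $N_i$ commute with each other. By Lemma 5.1, every summand of $A$ other than $A_i$ acts trivially on $N_i$. Hence
$$S=A_E\times S_0\times S_1\times\dots\times S_m,\qquad S_i=N_i\rtimes A_i.\tag{5.2}$$
For $i\ge1$, the factor $S_i$ is a purely real Heintze group.

### 5.2. Quasiflats with asymptotically linear height

**Lemma 5.2.** *Let $V$ be a Euclidean space, and let $P:V\to S'$ be a Lipschitz quasi-isometric embedding with $P(0)=e$. Suppose $\pi'P(v)=\Theta v+o(|v|)$ for a linear map $\Theta:V\to A'$. Then $\Theta$ is injective. If it is bijective, there is $y\in N'$ with $d(P(v),yA')=o(|v|)$.*

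*Proof.* Write $P(v)=(n(v),h(v))$, and let $\ell$ be the Lipschitz constant. For $|w|\le1$, the element $\alpha_{-h(v)}(n(v)^{-1}n(v+w))$ is uniformly bounded. By (4.1),
$$d\big((n(v),a),(n(v+w),a)\big)\le C\|\alpha_{h(v)-a}\|\qquad(|w|\le1,\ a\in A').\tag{5.3}$$
Choose $b\in A'$ on which all weights of $N'$ are positive, and fix $\varepsilon>0$.

Suppose $\Theta v=0$ for a unit vector $v$. Let $T$ be a large integer. Then $|h(kv)|=o(T)$ uniformly for $0\le k\le T$. At the height $a=\varepsilon Tb$, (5.1) and (5.3) give
$$d\big((e,a),(n(Tv),a)\big)\le CTe^{-c\varepsilon T+o(T)}\le1.$$
So $d(e,P(Tv))\le2\varepsilon T|b|+o(T)$. For small $\varepsilon$ this contradicts the lower quasi-isometry bound. Hence $\Theta$ is injective.

Now let $\Theta$ be bijective. Rescale $b$ so that $\Theta w=-b$ for a unit vector $w$. For fixed $v$ we have $h(v+kw)=-kb+o(k)$. By (5.1) and (5.3), the sequence $n(v+kw)$ converges as $k\to\infty$, and its limit $y$ does not depend on $v$.

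Put $k_0=\lceil\varepsilon|v|\rceil$. As $|v|\to\infty$, we have $h(v+kw)-h(v)=-kb+o(k)$ uniformly for $k\ge k_0$. Summing (5.3) at the height $a=h(v)$ gives, for large $|v|$,
$$d\big((n(v+k_0w),h(v)),\,(y,h(v))\big)\le\sum_{k\ge k_0}Ce^{-ck/2}\le1.$$
The first of these points is within $2\ell k_0$ of $P(v)$. So $d(P(v),yA')\le2\ell k_0+1$, and $\varepsilon$ was arbitrary. ∎

Let $H$ be either $S$ or a Euclidean space. Put $V=A$ in the first case and $V=H$ in the second. Let $F:H\to S'$ be a Lipschitz quasi-isometric embedding with $F(e)=e$. The group $H$ acts on such maps by
$$(F\cdot s)(x)=F(s)^{-1}F(sx).$$
The orbit closure of $F$ is compact, and it consists of embeddings with the same constants. Choose an ergodic $H$-invariant probability measure $\mu$ on it, with support $\Omega$. It is $V$-ergodic, by Lemma 2.1(a) in the case $H=S$. For $G\in\Omega$ put $h_G=\pi'\circ G$. Then
$$h_G(ss')=h_G(s)+h_{G\cdot s}(s').\tag{5.4}$$

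**Lemma 5.3.** *There is an injective linear map $\Theta:V\to A'$ such that $h_G(v)=\Theta v+o(|v|)$ on $V$ for almost every $G$.*

*Proof.* Put $\Theta v=\int h_G(v)\,d\mu(G)$. This is continuous, and additive by (5.4). For fixed $v$, Birkhoff's theorem shows that $h_G(kv)/k$ converges almost everywhere. The limit is $V$-invariant, since $|h_{G\cdot w}(kv)-h_G(kv)|\le2\ell|w|$. So it equals $\Theta v$ almost everywhere. Applying this to a countable dense set of $v$ and using the Lipschitz bound gives the estimate. Injectivity follows from Lemma 5.2. ∎

In particular, $M'$ has no flat of dimension greater than $\dim A'$.

### 5.3. Proof of Theorem 1

An isomorphism $S\to S'$ is a bilipschitz diffeomorphism, so only the other direction needs proof.

Let $F:S\to S'$ be a quasi-isometry. We may assume that $F$ is Lipschitz: restrict it to a net, and interpolate using a uniformly Lipschitz partition of unity and barycenters in $M'$. We may also assume $F(e)=e$.

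Take $\mu,\Omega,\Theta$ as above, with $H=S$. Lemma 5.3 gives $\dim A\le\dim A'$, and equality holds by symmetry. We may assume this dimension is positive, since otherwise both spaces are points. Identify $A'$ with $A$ by $\Theta$. Call $G\in\Omega$ **generic** if $h_G(a)=a+o(|a|)$ on $A$. Generic maps are dense in $\Omega$. All constants below are uniform over $G\in\Omega$.

**Step 1: flats go to flats.** By Lemma 5.2 and (Q2), there is $D$ such that, for generic $G$, the set $G(A)$ is within Hausdorff distance $D$ of a coset $y(G)A$. The element $y(G)$ is unique. It lies in a fixed compact set, because $G(e)=e$. The Hausdorff bound is a closed condition on the pair $(G,y)$. So $y(G)$ exists for every $G\in\Omega$ and is continuous in $G$.

Apply this to $G\cdot x$. We obtain maps $f_G:N\to N'$, with $f_G(x)$ jointly continuous in $(G,x)$, such that
$$d_{\rm Haus}\big(G(xA),f_G(x)A\big)\le D,\qquad d\big(G(x,a),\,(f_G(x),h_G(x,a))\big)\le2D.\tag{5.5}$$
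Each $f_G$ is injective, since distinct cosets are at infinite Hausdorff distance. The maps $f_G$ are proper, uniformly in $G$, because $d(e,f_G(x)A)\ge d(e,xA)/\ell-C$.

Let $S$ act on $N=S/A$ by $(x,a)*y=x\,\alpha_ay$, and similarly for $S'$. By uniqueness in (5.5),
$$f_G(s*x)=G(s)*f_{G\cdot s}(x).\tag{5.6}$$

**Step 2: rays go to rays.** Let $r=\mathbb R_{>0}\chi$ be a ray of $S$, and let $e\ne u\in N_r$. Put
$$u_G=f_G(e)^{-1}f_G(u)\ne e.$$
If $\chi(a)>0$, the points $(e,ta)$ and $(u,ta)$ stay a bounded distance apart for $t\ge0$. By (5.5) and (4.1), $\alpha_{-h_G(ta)}u_G$ is bounded for $t\ge0$.

Suppose $G$ is generic and $\log u_G$ has a nonzero component of weight $\nu$. The norm of the corresponding component of $\alpha_{-h_G(ta)}\log u_G$ is $e^{-t\nu(a)+o(t)}$. So $\nu(a)\ge0$ whenever $\chi(a)>0$, which means that $\nu\in r$.

Thus $r$ is a ray of $S'$, and $u_G\in N'_r$. By continuity and (5.6),
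$$f_G(xN_r)\subset f_G(x)N'_r\qquad(G\in\Omega,\ x\in N).\tag{5.7}$$
Invariance of domain gives $\dim N_r\le\dim N'_r$. Summing over $r$ gives $\dim N\le\dim N'$, and equality holds by symmetry. Therefore $S$ and $S'$ have the same rays, and $\dim N_r=\dim N'_r$ for every $r$.

In particular, the same decomposition of $A$ gives both (5.2) and
$$S'=A_E\times S'_0\times\dots\times S'_m,\qquad S_i'=N_i'\rtimes A_i,\qquad\dim N'_i=\dim N_i.$$

**Step 3: control of the height.** Keep $r,\chi,u$ as in Step 2. The elements $u_G$, for $G\in\Omega$, form a compact subset of $N'_r\setminus\{e\}$. If $a\in\ker\chi$, then $a*u=u$ by Lemma 5.1, and (5.6) gives
$$u_G=\alpha_{h_G(a)}\,u_{G\cdot a}.$$
By Lemma 5.1 for $S'$, the action of $\alpha_h$ on $N'_r$ depends only on $\chi(h)$. It expands without bound as $\chi(h)\to+\infty$, and contracts to $e$ as $\chi(h)\to-\infty$. Hence
$$|\chi(h_G(a))|\le C\qquad(G\in\Omega,\ a\in\ker\chi).\tag{5.8}$$

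Now suppose $r$ is not isolated. Then there is a minimal linear relation $\chi_1+\dots+\chi_k=0$, where $\chi_1=\chi$ and the $\chi_j$ are nonzero real multiples of weights on distinct rays. No two rays are opposite, so $k\ge3$.

Fix a generic $G$. By (5.4) and (5.8), there are functions $p_j:\mathbb R\to\mathbb R$ with $p_j(0)=0$ and
$$\chi_j(h_G(a))=p_j(\chi_j(a))+O(1)\qquad(a\in A).$$
By minimality, $a\mapsto(\chi_j(a))_j$ maps onto the hyperplane $\sum t_j=0$. Since $\sum_j\chi_j(h_G(a))=0$, we obtain
$$p_1(s)+p_2(t)+p_3(-s-t)=O(1)\qquad(s,t\in\mathbb R).$$
Setting $s=0$ or $t=0$ shows that $p_1(t)$, $p_2(t)$ and $-p_3(-t)$ agree up to $O(1)$. Hence $p_1(2t)=2p_1(t)+O(1)$, and therefore $|2^{-n}p_1(2^nt)-p_1(t)|\le C$ for all $n$.

Genericity gives $2^{-n}p_1(2^nt)\to t$, so $p_1(t)=t+O(1)$. The constants do not depend on $G$. By density,
$$|\chi(h_G(a)-a)|\le C\qquad(G\in\Omega,\ a\in A,\ \chi\text{ a weight in }U_0).\tag{5.9}$$

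**Step 4: the factors are quasi-isometric.** Fix $i\in\{0,\dots,m\}$. Let $G_i:S_i\to S'_i$ be the restriction of $G$ to $S_i$, followed by the projection to $S_i'$. It is Lipschitz. We show that it is coarsely surjective and uniformly proper. Since both spaces are geodesic, it is then a quasi-isometry.

The group $N_i$ is generated by the $N_r$ with $r\subset U_i$. So (5.7) gives $f_G(N_i)\subset f_G(e)N'_i$. This restriction of $f_G$ is a proper continuous injection between connected manifolds of equal dimension, so it is onto. By (5.5), the projection of $G(N_iA)$ is coarsely dense in $S'_i$.

Let $x\in N_i$, and change $a\in A$ by a vector in the summands other than $A_i$. By (5.4) and (5.8), the $A_i$-component of $h_G(x,a)$ changes by a bounded amount. By (5.5), so does the projection of $G(x,a)$ to $S_i'$. Hence $G_i(S_i)$ is coarsely dense in $S_i'$.

For uniform properness, note that $G_i(s)^{-1}G_i(ss')=(G\cdot s)_i(s')$. So it suffices to prove the following: if $(G,s)$ ranges over a subset of $\Omega\times S_i$ on which $G_i(s)$ is bounded, then $s$ is bounded.

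Write $s=(x,a)$, and fix $y\in N_i$. By (5.6), the $N'_i$-component of $f_G(s*y)$ is bounded. Its other components are those of $f_G(e)$, so they are bounded too. By the uniform properness of the maps $f_G$, the point $s*y=x\,\alpha_ay$ is bounded. Taking $y=e$ bounds $x$. Letting $\log y$ run through a basis then bounds $\alpha_a$ on $\mathfrak n_i$.

We also have $(G\cdot s)_i(s^{-1})=G_i(s)^{-1}$. So the same argument, applied to $(G\cdot s,s^{-1})$, bounds $\alpha_{-a}$ on $\mathfrak n_i$. The weights of $N_i$ span $A_i^*$, so $a$ is bounded, as required.

**Step 5: the factors are isomorphic.** For $i\ge1$, Step 4 and Theorem 2(b) give $S_i\cong S'_i$.

For $i=0$, let $h^0_G$ be the $A_0$-component of $h_G$. By (5.9), $h^0_G(a)=a+O(1)$ for $a\in A_0$. Given $x\in N_0$, choose $a\in A_0$ with $d(e,\alpha_{-a}x)\le1$. A large multiple of the $A_0$-component of $b$ will do. Applying (5.4) to the identity $x\cdot a=a\cdot\alpha_{-a}x$ in $S$ gives
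$$h^0_G(x)+h^0_{G\cdot x}(a)=h^0_G(a)+h^0_{G\cdot a}(\alpha_{-a}x).$$
Hence $h^0_G(x)=O(1)$. By (5.4) again, $h^0_G(x,a)=a+O(1)$ on all of $S_0$. So the quasi-isometry $G_0$ satisfies the hypothesis of Proposition 4.2, and $S_0\cong S'_0$.

All the factors in (5.2) are now matched, so $S\cong S'$. ∎
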